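\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\fl}{\mathrm{fl}}
\newcommand{\step}[1]{\par\smallskip\noindent\emph{#1}}

\title{Every Regular Language Has Generalised Star-Height at Most Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every regular language is described by an expression using Boolean
operations, concatenation and star in which stars are nested at most two deep.
The best previous bound was three. The proof evaluates a morphism into a finite
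monoid, up to translations in a vector space, by letting the places where a word
is cut carry the state of the computation. The generalised star-height hierarchy
thus has no level beyond $0$, $1$ and $2$. Whether the last two coincide remains
open.
\end{abstract}

\section{Introduction}

A class of regular languages is usually considered understood once we know which
finite monoids, or which morphisms onto finite monoids, recognise its members.
The model for such results is Sch\"utzenberger's theorem on star-free
languages~\cite{Sch}. Many natural classes are not known to be closed under all
inverse morphisms, and varieties of stamps~\cite{Str,PS} were introduced to deal
with them. Grosshans's study of joins with $\mathbf{LI}$~\cite{Gro}, which starts
from stamps that treat a bounded prefix and suffix separately, is one
characterisation obtained in this framework. Among the oldest classes that fit
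the framework and have resisted characterisation are those defined by
generalised star-height.

The \emph{generalised star-height} of a regular language is the least nesting
depth of stars in an expression for it, when complement is allowed besides union,
concatenation and star. Without complement, every depth is needed~\cite{Egg,DS}.
With complement, no language of height greater than one is known, and it has long
been asked whether one exists~\cite{Brz}. Height at most one has been proved for
the languages recognised by commutative groups~\cite{Hen} and by nilpotent groups
of class two~\cite{PST}, and for some further families~\cite{PST,BR}. Pin,
Straubing and Th\'erien~\cite{PST} also showed that the languages of height at
most $n$ are closed under quotients and inverse alphabetic morphisms. Bounds
valid for all regular languages are very recent. The best we know of is three,
obtained in a preprint of OpenAI~\cite{OAI}. In this paper, we prove the
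following.

\begin{theorem}\label{thm:main}
Every regular language has generalised star-height at most two.
\end{theorem}

So for every $n\geq2$, the languages of height at most $n$ correspond to the
variety of all stamps. We do not settle the case $n=1$.

Let $\varphi\colon\Sigma^*\to M$ be a stamp and let $M$ act linearly on a vector
space. A \emph{track} starts from a vector $x$, is multiplied by the images of
the successive letters, and is now and then translated by a vector that does not
depend on $x$. Subtracting two tracks removes the translations and reveals
$\varphi(w)$. To follow a track with a star, we cut the word so that the place of
each cut informs the next factor about the state. The difficulty is that a star
accepts every concatenation of its factors. The factor to the right of a cut must
therefore be correct for \emph{every} left side after which a cut is allowed. Our
proof rests on two results.
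\begin{enumerate}
\item Suppose that words are parsed by a finite prefix code, and that a cut
inside a code word can carry a message, which arrives with an arbitrary additive
noise. Then stars over finite languages suffice to evaluate products in any
finite monoid along the code words.
\item There is a prefix code, whose words we call episodes, together with a
system of cuts that is correct on all words and that serves every track at each
\emph{exceptional} episode. Sequences without exceptional episodes satisfy the
hypothesis of the first result.
\end{enumerate}
The first result gives the inner stars and the second gives the outer one.

The idea of running the computation along a prefix code of word pieces
is that of~\cite{OAI}. We use no result of that preprint, and we claim no
priority over it for the general device of computing up to translations. Encoding
a state in the place of a cut goes back at least to the padding construction
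of~\cite{PST}. Our markers are those of Krieger~\cite{Kri}, and our other
combinatorial tools come from the Lov\'asz local lemma~\cite{EL}. What gives
height two is that a single outer star deals both with long periodic factors and
with the configurations that would desynchronise the inner stars.

\paragraph{Organisation of the article.}
Section~\ref{sec:prelim} fixes notation and Section~\ref{sec:tools} states the
combinatorial tools, whose proofs are in the appendix. Section~\ref{sec:inner}
proves the first result above. The second is proved in
Sections~\ref{sec:episodes} and~\ref{sec:channel}, and Section~\ref{sec:main}
derives Theorem~\ref{thm:main}.

\section{Preliminaries}\label{sec:prelim}

\paragraph{General notations.}
We write $[n]=\{1,\dots,n\}$ and $\Z_n=\Z/n\Z$. A \emph{space} is a finite vector
space over $\F_3$. For $h\in H^N$, the tuple $h[k\leftarrow a]$ is $h$ with its
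$k$-th entry replaced by $a$. These tuples, for $a\in H$, form the \emph{line}
through $h$ in direction $k$.

\paragraph{Words and languages.}
Position $i$ of a word $w$ is the boundary after its first $i$ letters, and
$w[i,j)$ is the factor between positions $i$ and $j$. A \emph{prefix code} is a
set of non-empty words none of which is a proper prefix of another. A word is
\emph{$\ell$-periodic} if it has a period less than $\ell$. We freely use two
consequences of the theorem of Fine and Wilf~\cite{FW}. Two $\ell$-periodic words
of the same length that agree on $2\ell$ consecutive letters are equal. Two
$\ell$-periodic factors that overlap in at least $2\ell$ letters together form an
$\ell$-periodic factor.

\paragraph{Star-height.}
\emph{Height} always means generalised star-height. Finite languages and
$\Sigma^*$ have height $0$. Boolean operations and concatenation do not increase
the height, and a star increases it by at most one. A regular subset of a finite
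union of languages $uv^*u'$, with $u,v,u'$ words, is again such a union and so
has height at most one.

\paragraph{Monoids and stamps.}
A \emph{stamp} is a surjective morphism $\varphi\colon\Sigma^*\to M$ onto a
finite monoid. Every regular language is a union of languages $\varphi^{-1}(m)$
for some stamp. The monoid $M$ acts linearly on the right on the space $\F_3^M$
with basis $M$. An affine map $x\mapsto xm+c$ determines $m$: subtract the image
of the zero vector from the image of the identity of $M$.

\section{Tables, clocks and markers}\label{sec:tools}

In this section, we state two combinatorial lemmata and three consequences of the
first.

\begin{lemma}\label{lem:lines}
Let $H,J$ be finite non-empty sets and $G$ a space. There exist $N$ and
$j_1,\dots,j_N\in J$ with the following property. Given functions
$f_{h,k}\colon H\to G$ for $h\in H^N$ and $k\in[N]$, every function from one line
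of $H^N$ to $G$ extends to some $c\colon H^N\to G$ such that, for all $h\in H^N$
and $j\in J$, there is a $k$ with $j_k=j$ for which
$a\mapsto c(h[k\leftarrow a])+f_{h,k}(a)$ is constant.
\end{lemma}

Let $M$ be a finite monoid and $V=\F_3^M$. Apply the lemma with $H=M$ and
$J=G=V$, and write $x_k$ for $j_k$. Given $c\colon M^N\to V$, a line in direction
$k$ is \emph{flat with output $y$} if
\[
x_kh_1\cdots h_N+c(h)=y\quad\text{for all $h$ on the line.}
\]
We call $c$ a \emph{table} if, for all $h\in M^N$ and $x\in V$, some flat line
through $h$ has a direction $k$ with $x_k=x$. Thus each track can ignore one of
the $N$ factors. Taking
$f_{h,k}(a)=x_kh_1\cdots h_{k-1}ah_{k+1}\cdots h_N$ gives the following.

\begin{corollary}\label{cor:tables}
For every line and every $y\in V$, there is a table for which that line is flat
with output $y$.
\end{corollary}

The next statement will be used to select tables.

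\begin{corollary}\label{cor:select}
Let $\mathcal T$ be a finite non-empty set and $H$ a space. There exist a space
$G_1$, a map $C\colon G_1\to\mathcal T$ and linear maps
$\iota_1,\dots,\iota_K\colon H\to G_1$ such that, for every
$\gamma\colon H\to\mathcal T$, the condition
\[
C(\tau+\iota_\kappa(a))=\gamma(a)\quad\text{for all }a\in H
\]
can be met in each of the following ways:
\begin{enumerate}
\item by choosing $\kappa$, given any $\tau$ with $C(\tau)=\gamma(0)$;
\item by choosing $\tau$, given any $\kappa$.
\end{enumerate}
\end{corollary}

Lengths of words are counted in cyclic groups. The following lets a cyclic group
imitate a space.

\begin{corollary}\label{cor:clock}
Every space $G$ has a \emph{clock} $(P,S,T,\lambda,\chi)$, consisting of an
integer $P\geq1$, sets $S,T\subseteq\Z_P$ and maps $\lambda\colon S\to G$ and
$\chi\colon\Z_P\to G$, such that $0\in S$, $\lambda(0)=0$ and:
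\begin{enumerate}
\item $\chi(t+s)=\chi(t)+\lambda(s)$ for all $t\in T$ and $s\in S$;
\item for all $n\in\Z_P$ and $x\in G$, some $s\in S$ has $\lambda(s)=x$ and
$n-s\in T$.
\end{enumerate}
\end{corollary}

Finally, we need a form of Krieger's marker lemma~\cite{Kri}.

\begin{lemma}\label{lem:markers}
For every alphabet and every $\ell\geq2$, there are $R\geq8\ell$ and a set of
\emph{marker words} of length $R$, none of them $\ell$-periodic, with the
following properties. Call $i$ a \emph{marker} of $w$ if $w[i,i+R)$ is a marker
word.
\begin{enumerate}
\item Distinct markers are at distance at least $\ell$.
\item If $i+R\leq j\leq|w|-R$ and $[i,j)$ contains no marker, then $w[i+R,j)$ is
$\ell$-periodic.
\end{enumerate}
\end{lemma}

\section{Computing through a noisy channel}\label{sec:inner}

In this section, we construct the inner stars.

\begin{definition}\label{def:channel}
Let $\G$ be a space. Consider a finite prefix code $E$, a set of
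\emph{forbidden} triples of code words, a finite set $Z$ of \emph{offsets}
smaller than the length of every code word, a \emph{message} map
$g\colon Z\to\G$, a \emph{noise} map $\nu\colon E\to\G$ and a constant $C_0$. A
word of $E^*$ is \emph{ordinary} if no three consecutive code words in it form a
forbidden triple.

Consider an occurrence of a code word $e$ in an ordinary word, followed by a
suffix $v$ with $|v|\geq C_0$. It is \emph{usable} if every element of $\G$ is
the message of an offset $q$ with the following property. Whenever $|u|=q'\in Z$
and $u\cdot(ev)[q,q+C_0)$ is a prefix of an ordinary word, the first code word
$e'$ of the latter satisfies
\[
|e'|-q'=|e|-q\qquad\text{and}\qquad\nu(e')-g(q')=\nu(e)-g(q).
\]
These data form a \emph{channel over $\G$} if, among any three consecutive
occurrences as above, at least one is usable.
\end{definition}

So the right side of the cut knows where the code word ends. It learns the
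message only up to a noise over which we have no control.

\begin{proposition}\label{ptn:inner}
For every finite monoid $M'$ there is a space $\G$ with the following property.
Take any channel over $\G$, any $f\colon E\times E\times E\to M'$ and any
$m\in M'$. Then the ordinary words $e_{-2}e_{-1}e_0\cdots e_{n-1}$ such that
$f_0\cdots f_{n-1}=m$, where $f_j=f(e_{j-2},e_{j-1},e_j)$, form a language of
height at most one.
\end{proposition}

\begin{proof}
We define $\G$, a counter, the tracks and the allowed cuts, in this order.

\step{The space $\G$.}
Let $V'=\F_3^{M'}$, let $N,x_1,\dots,x_N$ be as in Section~\ref{sec:tools} for
$M'$, and let $\mathcal T$ be the set of tables. Identify the sequences over $M'$
of length less than $N$ with distinct elements of a space $H$.
Corollary~\ref{cor:select} gives $G_1$, $C$ and $\iota_1,\dots,\iota_K$. Put
$n_0=(3K+2)N$ and $\ell=10n_0$. In this proof, periodic means $\ell$-periodic.

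Let $G_2$ be the space with basis
$\{\varepsilon_k\mid k\in\Z_{n_0}\cup\{*\}\}$. Its elements are called
\emph{flags}. Apply Lemma~\ref{lem:markers} to the alphabet $G_2$ and to $\ell$,
let $R_0$ be the length of the marker words and put $D=n_0+R_0+1$. A
\emph{history} is a word of $2D$ flags. Fix a space $G_3$ and a surjective
function $G_3\to\Z_{n_0}$. An element $\omega$ of $\G$ consists of:
\begin{itemize}
\item a flag $\omega^\fl$;
\item an array $\omega^\eta\colon[D]\times G_2\to G_3$ for each history $\eta$;
\item a vector $\omega^{\eta,k}\in G_1$ for each history $\eta$ and each
$k\in\Z_{n_0}$.
\end{itemize}

\step{The counter.}
Consider an ordinary word. Time $j$ is the position at which $e_j$ begins. Put
$\nu_j=\nu(e_j)$ for $j\geq0$ and $\nu_j=0$ for all $j<0$. Let $a_j=\nu_j^\fl$
and $\eta_j=a_{j-2D}\cdots a_{j-1}$. We define $k_t\in\Z_{n_0}$ by $k_0=0$ and
$k_t=k_{t-1}+1$, except at two kinds of \emph{resets}. Let
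$u_t=a_{t-D+1}\cdots a_{t-n_0-1}$, a word of length $R_0$.
\begin{itemize}
\item If $u_t$ is a marker word, then $t$ is a \emph{marker reset} and $k_t=0$.
\item If $u_t$ is periodic, its periodic extension to the left gives
\emph{expected} values for the earlier flags. Let $d$ be $a_{t-D}$ minus its
expected value. If $d\neq0$, then $t$ is a \emph{defect reset}. If moreover the
$2\ell$ flags before $a_{t-D}$ are as expected and
$d=\varepsilon_{k'}-\varepsilon_k$ with $k\neq*$, we put $k_t=k+D$. (Over $\F_3$,
this $d$ determines $k$.) At every other defect reset, $k_t$ is the image in
$\Z_{n_0}$ of
\begin{equation}\label{eq:sum}
\sum_{i=t-D}^{t-1}\nu_i^{\eta_i}(t-i,d).
\end{equation}
\end{itemize}
Marker resets are at least $\ell$ apart. So are defect resets: if $u_t$ and
$u_{t'}$ are periodic and $t<t'\leq t+\ell$, then together they form a periodic
word, which contains $a_{t'-D}$.

A \emph{round} is a sequence $e_t\cdots e_{t+n_0-1}$ with $k_t=0$ and no reset
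strictly between $t$ and $t+n_0$. Rounds are disjoint, and whether one starts at
time $t$ depends only on the code words before $t$. Any $\ell$ consecutive times
include at most two resets, so any $D$ consecutive code words include a round.

\step{The tracks.}
Divide each round into $N$ \emph{blocks} of $3K+2$ code words, and let $h_b$ be
the product of the $f_j$ over block $b$. The \emph{key} of the round is
$\tau=\sum_j\nu_j^{\eta_j,k_j}$, summed over the round. Track $x\in V'$ has state
$x$ at time $0$. Its state is multiplied by $f_j$ along $e_j$, and
$C(\tau)(h_1,\dots,h_N)$ is added to it at the end of each round. The final state
is an affine function of $x$ with linear part $f_0\cdots f_{n-1}$. It is
therefore enough to express, for all $x$ and $y$, that track $x$ ends in state
$y$.

\step{The cuts.}
Suppose that $e_j$ lies in a round that has started, and that it is code word
number $3\kappa-2$, $3\kappa-1$ or $3\kappa$ of block $b$, with $\kappa\in[K]$.
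The position at offset $q$ in $e_j$ is \emph{marked for $x$} if track $x$ has
state $x_b$ at the start of the round and
\begin{align}
g(q)^\fl&=\varepsilon_{k_j}\text{ if $\eta_j$ is periodic, and }
\varepsilon_*\text{ otherwise},\label{eq:m1}\\
g(q)^{\eta_j}(t-j,d)&=-\sum_{i=t-D}^{j-1}\nu_i^{\eta_i}(t-i,d)
\qquad(j<t\leq j+D,\ d\in G_2),\label{eq:m2}\\
g(q)^{\eta_j,k_j}&=\iota_\kappa(h_1,\dots,h_{b-1})
-\sum_{i<j\text{ in the round}}\nu_i^{\eta_i,k_i}.\label{eq:m3}
\end{align}
This depends only on the prefix ending at that position, which we also call
marked for $x$.

Let $\mathcal K$ be the set of words $v$ such that, for all $x$ and all $u$
marked for $x$, if $uv$ is a prefix of an ordinary word then $uv$ is marked for
$x$. Let $\mathcal K_y$ be the set of words $v$ such that, for all $x$ and all
$u$ marked for $x$, if $uv$ is ordinary then track $x$ ends in state $y$ on $uv$.

\begin{claim}\label{clm:cut}
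There is a constant $C_1$ such that the following holds for every ordinary word
$w$ and every track $x$, with final state $y$. Any $C_1$ consecutive code words
after time $0$ contain a position $i$ marked for $x$ such that
$w[i,|w|)\in\mathcal K_y$, and $w[i,i')\in\mathcal K$ for every $i'$ marked for
$x$ beyond these code words.
\end{claim}

We first finish the proof using the claim. Let $X_x$ be the set of prefixes
marked for $x$. Restrict $X_x$, $\mathcal K$ and $\mathcal K_y$ to words of
length at most a large constant. A sufficiently long ordinary word then belongs
to $X_x\mathcal K^*\mathcal K_y$ if and only if track $x$ ends in state $y$. One
direction follows from the definitions and the other from the claim. The set of
ordinary words is obtained from $E^*$ by removing finitely many languages
$E^*ee'e''E^*$. All stars here are applied to finite languages, and the finitely
many short words can be listed. It remains to prove Claim~\ref{clm:cut}.

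\step{Choosing a round.}
Write $f[t,t')=f_t\cdots f_{t'-1}$. In the given range take $|M'|+1$ times spaced
$100D$ apart, the last being $J$. We choose $C_1$ so that at least $n_0+C_0$ code
words of the range remain after $J$. Two of these times $t$ give the same product
$f[t,J)$. As $V'f[t,J)$ increases with $t$, there is a time $t_*\leq J-100D$ in
the range such that
\begin{equation}\label{eq:image}
V'f[t,J)\text{ is the same subspace for all }t\in[t_*,t_*+100D].
\end{equation}
Call a time $j$ \emph{calm} if there is a marker reset in $(j+3D,j+20D]$, or if
$a_{j-2D}\cdots a_{j+4D}$ is periodic. If there is a marker reset in
$(t_*+4D,t_*+20D]$, all times in $[t_*,t_*+D]$ are calm. Otherwise
Lemma~\ref{lem:markers} shows that all times in $[t_*+6D,t_*+7D]$ are calm.
Choose a round within such a calm interval.

\step{Choosing a code word.}
Let $\tau$ and $h$ be the key and the block values of this round. The table
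$C(\tau)$ has a flat line through $h$ in a direction $b$ such that $x_b$ is the
state of track $x$ at the start of the round. Let $y_0$ be its output. Put
$\gamma(0)=C(\tau)$. For each $h'\in(M')^{b-1}$ other than $h_{<b}$, let
$\gamma(h'-h_{<b})$ be a table for which the line $(h',\cdot,h_{>b})$ is flat
with output $y_0$. Extend $\gamma$ arbitrarily to $H$.
Corollary~\ref{cor:select}(1) gives a $\kappa$. Let $e_j$ be a usable one among
code words $3\kappa-2$, $3\kappa-1$ and $3\kappa$ of block $b$.

We shall cut $e_j$ at the offset $q$ given by usability for a suitable message.
Put $\omega=\nu_j-g(q)$. Conditions \eqref{eq:m1}--\eqref{eq:m3} prescribe three
components of the message, and they ensure that the position is marked for $x$.
We remain free to choose $\omega^\eta$ for $\eta\neq\eta_j$ and
$\omega^{\eta,k}$ for $(\eta,k)\neq(\eta_j,k_j)$.

\step{Rivals.}
A \emph{rival} is a prefix marked for some track which, when followed by the
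$C_0$ letters after our cut, is a prefix of an ordinary word. Continue it by the
rest of $w$, and shift its times so that the cut is in code word $j$. By
usability, it has the same code words as $w$ from time $j+1$ on, and hence the
same $f_t$ for $t\geq j+3$. Its \emph{type} $(\eta,k)$ consists of its history
and its counter at time $j$. Usability and \eqref{eq:m1}--\eqref{eq:m3} give
three facts.
\begin{itemize}
\item Its flag at time $j$ is $\omega^\fl+\varepsilon_k$ if $\eta$ is periodic,
and $\omega^\fl+\varepsilon_*$ otherwise.
\item For $j<t\leq j+D$, the terms with $i\leq j$ of its sum~\eqref{eq:sum} add
up to $\omega^\eta(t-j,d)$.
\item The terms up to $j$ of its key add up to
$\omega^{\eta,k}+\iota_{\kappa'}(h')$. Here $h'$ lists its completed block
values, and $\kappa'$ is determined by $k$.
\end{itemize}
In particular its later histories, counters and rounds depend only on its type,
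on $\omega^\fl$ and on $\omega^\eta$. Its histories agree with those of $w$ after
time $j+2D$, and its sums~\eqref{eq:sum} agree with those of $w$ for $t>j+3D$.

\step{Making the counters agree.}
We choose the $\omega^\eta$ so that all rivals have the counter of $w$ from time
$j+20D$ on. If there is a marker reset in $(j+3D,j+20D]$, any choice works.
Otherwise $a_{j-2D}\cdots a_{j+4D}$ is periodic, so $w$ has no reset in
$(j,j+4D]$. Rivals of type $(\eta_j,k_j)$ already have the right counter.

For any other rival, let $i\leq j$ be the last time at which its flag differs
from that of $w$, and let $d$ be the difference. One possibility is that $i=j$
and $d=\varepsilon_{k'}-\varepsilon_{k_j}$ for some $k'$. The only other is that
$\eta$ is periodic and different from $\eta_j$, and then $i\geq j-2\ell$. In both
cases the rival has a defect reset at $t=i+D>j$ and no reset in $(t,j+4D]$. It
suffices to give it the right counter at time $t$.

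Suppose the $2\ell$ flags before time $i$ are as expected. Then $i=j$, since
otherwise the periodic words $\eta$ and $\eta_j$ would be equal. The counter
becomes $k_j+D$, as required.

Suppose they are not as expected. Then $\eta\neq\eta_j$ and the counter is given
by~\eqref{eq:sum}, so we can prescribe it by choosing $\omega^\eta(t-j,d)$. These
choices do not conflict. Indeed, for fixed $\eta$, the pair $(t,d)$ determines
the rival's flag at time $j$, and hence all the later terms of the sum.

\step{Making the states agree.}
A rival of type $(\eta_j,k_j)$ has key $\tau+\iota_\kappa(h'-h_{<b})$, and its
block values after block $b$ are $h_{>b}$. By the choice of $\kappa$, its track
ends the round in state $y_0$. It agrees with track $x$ of $w$ from then on.

Fix now another type. The rivals of this type share their current block number,
their later block values and the end $t'\geq j+3$ of their current round. By
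Corollaries~\ref{cor:tables} and~\ref{cor:select}(2), we can choose
$\omega^{\eta,k}$ so that all their tracks have one prescribed state $y'$ at time
$t'$. The vectors added in later rounds depend neither on this choice nor on the
rival within the type. Those added after time $t''=j+21D$ are the same as in $w$.
So the state at time $J$ differs from that of track $x$ of $w$ by
\[
y'f[t',J)+y''f[t'',J),
\]
for a vector $y''$ independent of $y'$. By~\eqref{eq:image}, some $y'$ makes this
difference zero.

With these choices, the track of every rival agrees with track $x$ of $w$ from
time $J$ on. It has the same final state, and the same marked positions in all
rounds starting after $J$. This proves the claim and the proposition.
\end{proof}

\section{Episodes and contacts}\label{sec:episodes}

In this section, we construct the cuts of the outer star. Fix a stamp
$\varphi\colon\Sigma^*\to M$ and put $V=\F_3^M$.

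\subsection{Constants}

We use three kinds of positions. The outer star cuts at \emph{ports} when a
marker lies at a suitable distance, and at \emph{posts} inside long periodic
factors. The inner stars will cut near \emph{stations}. The constants are chosen
in the order in which they appear.

\paragraph{Table and clocks.}
Fix $N$, $x_1,\dots,x_N$ and a table $c$ for $M$, and a clock
$(P,S,T,\lambda,\chi)$ for $V$. Let $M'$ be the monoid of all maps $V\to V$,
composed from left to right, and let $\G$ be given by
Proposition~\ref{ptn:inner}. Fix a clock $(p,S',T',\lambda',\chi')$ for $\G$, and
view $S'$ as a subset of $\{0,\dots,p-1\}$.

\paragraph{Ports.}
Give each flat line of $c$ two ports. The ports are distinct numbers of the form
$10p\cdot2^i$, assigned in increasing order of direction. Choose
$0=W_0<\dots<W_N=W$, with $p$ dividing $W$, so that the ports of direction $k$
lie strictly between $W_{k-1}$ and $W_k$. A non-zero difference of two ports
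determines both of them.

\paragraph{Stations.}
A \emph{slot} is an element of $\Z_W\times S$. The stations are distinct numbers
of the form $100^iW$ with $i\geq1$. There are:
\begin{itemize}
\item two \emph{dense} stations, namely the smallest and the largest;
\item one \emph{sparse} station for each $s\in S'$;
\item one \emph{exact} station for each $s\in S'$, slot $\sigma$, port $a$ and
\emph{colour} in $\Z_9$.
\end{itemize}
A signed sum of at most six stations determines the coefficient of each station,
and distinct such sums differ by at least $100W$. Put
\begin{align*}
K_0&=\{z_1-z_2\mid z_2\text{ sparse},\ z_1\neq z_2\},\\
K_1&=\{z_1-z_2+z_3-z_4\mid z_2,z_3\text{ not exact}\},
\end{align*}
where the $z_i$ are stations. In $\kappa\in K_1$, at most one exact station has a
positive coefficient and at most one has a negative coefficient. The colour of
$\kappa$ is that of the latter, or $0$ if there is none. An exact station $z$
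\emph{fits} $\kappa$ if its coefficient in $\kappa$ is zero and its colour minus
that of $\kappa$ is in $\{1,2,3,4\}$. For a slot $\sigma$ and a port $a$, put
\[
K_2(\sigma,a)=\{\kappa-z+z'\mid\kappa\in K_1,\ z\text{ fits $\kappa$ and has slot
$\sigma$ and port $a$},\ z'\neq z\text{ a station}\}.
\]

\begin{lemma}\label{lem:disjoint}
The sets $K_2(\sigma,a)$ are pairwise disjoint, and disjoint from $K_0$.
\end{lemma}

\begin{proof}
The exact station $z$ has a negative coefficient in $\kappa-z+z'$, which never
happens in $K_0$. Suppose two representations of the same number use distinct
stations $z$ and $\tilde z$. Then each is the negative exact station in the
$\kappa$ of the other representation. So the difference of their colours and its
opposite both lie in $\{1,2,3,4\}\subseteq\Z_9$, which is impossible.
\end{proof}

\paragraph{Markers and posts.}
Let $X$ be the largest station plus $p$, and put $\theta=100X$. From now on,
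markers and $R$ are given by Lemma~\ref{lem:markers} for $\Sigma$ and
$\ell=10\theta$, and periodic means $\ell$-periodic. Put $\rho=100R$ and
$Q=W\cdot|M|!\cdot\ell!$. Every periodic word of length $Q$ has an idempotent
image under $\varphi$.

For each slot, each residue modulo $QP$ and each \emph{value} in $V$, choose a
post with that slot and value, lying in that residue class. We take the smallest
post to be at least $100(\rho+Q)$, and each further post to be at least ten times
the previous one. Let $t_0$ be ten times the largest post.

\subsection{Exits and episodes}

Exits are the words that may follow a cut of the outer star. We state the
definitions for an infinite word $v$.

A \emph{signal} of $v$ is a marker $n$ with $|a+n-\theta-\kappa|\leq2p$ for some
port $a$ and some $\kappa\in K_0$. It is then the only marker in $[0,2\theta]$,
and it determines $a$ and $\kappa$. Its \emph{target} is $n$ if $\kappa>0$. If
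$\kappa<0$, the target is the next marker, provided this is at most $n+2\rho$.
Otherwise the target is $n+2\rho$ and the signal is \emph{void}.

\begin{definition}
The word $v[0,t+\rho)$ is an \emph{exit} in each of the following cases.
\begin{description}
\item[Type $0$.] The word $v$ has a non-void signal with target $t$. The port of
the exit is the port $a$ above.
\item[Type $1$.] There are a post $o$, of slot $\sigma$, ports $a$ and $b$, an
element $\kappa\in K_2(\sigma,a)$ and a marker $n$ with
\[
|b+n-(o+\theta+\kappa-a)|\leq4p.
\]
Moreover, $v$ has no marker in $[2\theta,o-2R]$ and none within distance $3W$ of
$\theta+K_0$. Here $t$ is the first marker from $2\theta$ on, and the port of the
exit is $b$.
\item[Type $\infty$.] The first marker $t$ of $v$ is at least $t_0$ and divisible
by $W$, the word $v[0,t)$ is periodic, and $\lfloor t/Q\rfloor\bmod P\in T$.
\end{description}
An exit $u$ of type $\infty$ has \emph{output}
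$-\chi(\lfloor t/Q\rfloor)\varphi(u)$ and is always \emph{approved}. Now let $u$
be an exit with a port $b$, whose line passes through $h$ in direction $k$ and
has output $y$. The output of $u$ is $y\varphi(u[W-b,|u|))$. It is approved if
$\varphi(u[W_{i-1}-b,W_i-b))=h_i$ for all $i>k$.
\end{definition}

The three types exclude each other. The data in type $1$ are unique, by the
spacing of posts and markers and by Lemma~\ref{lem:disjoint}. All the conditions
depend only on the exit itself, since they involve no marker beyond $t+\rho-R$.

\begin{definition}
Let $w$ be an infinite word with a marker at some position at least $\theta$, and
let $m$ be the first such marker. A post $o$ is \emph{reached} if $m>o-R$. If a
post $o$ is reached and $w[o,\infty)$ has a signal, with target $t$, the
\emph{first episode} of $w$ is $w[0,o+t+\rho)$, and it is called an
\emph{island}. Otherwise the first episode is $w[0,m+\rho)$. We call $m$ the
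\emph{size} of the episode. A post $o$ is \emph{pending} if $m<o<m+R$ and there
is no marker in $[o,o+2\theta]$.
\end{definition}

An island requires $o-R<m\leq o+2\theta$, so its post is unique. Again everything
depends only on the episode itself. Hence the episodes form a prefix code, and
every finite word is uniquely a product of episodes followed by a
\emph{remainder}, which has no episode as a prefix. Whether a post $o$ is reached
depends only on $w[0,o)$. If $m\geq\theta+R$, then $w[\theta+R,m)$ is periodic.

We name five disjoint ranges of sizes, where $o$ and $o'$ denote posts. An
episode is \emph{short} if $m\leq3\rho$, \emph{near $o$} if $|m-o|\leq3R$,
\emph{double} if $|m-o-o'|\leq3R$, \emph{special} if $|m-(o-\rho)|\leq5R$, and
\emph{long} if $m\geq t_0/2$. Only an episode near a post can be an island or
have a pending post.

\begin{lemma}\label{lem:cases}
Let $i$ be a port or a reached post of an episode $e$, and suppose that an exit
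starts at $i$. Let $e^+$ denote the next episode. Then one of the following rows
applies.
\begin{center}
\begin{tabular}{llll}
$i$ & type & description & the exit ends with\\\hline
port & $0$ & $e$ is short & $e$\\
post & $0$ & $e$ is an island near $i$ & $e$\\
port & $1$ & $e$ is near a post, not an island, with no pending post & $e$\\
port & $1$ & $e$ is short and $e^+$ is special & $e^+$\\
post & $1$ & $e$ is double & $e$\\
post & $1$ & $e$ is near $i$ and $e^+$ is special & $e^+$\\
either & $\infty$ & $e$ is long & $e$\\
post & $\infty$ & $i$ is pending and $e^+$ is long & $e^+$
\end{tabular}
\end{center}
\end{lemma}

\begin{proof}
We measure positions from the start of $e$. For type $0$ at a port, the signal is
within $2W$ of $\theta+\kappa$, so it is at least $\theta$ exactly when
$\kappa>0$. Hence the target is at position $m$, and $m\leq3\rho$. For type $0$
at a post, this is the definition of an island.

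For type $1$, with post $o$, let $n_*$ be the first marker from $i+2\theta$ on.
Then $o-2R<n_*-i<o+2\theta$, and the exit ends at $n_*+\rho$.

Suppose $m<n_*$. Then $m<i+2\theta$, so $e$ is short if $i$ is a port and near
$i$ if $i$ is a post. It is not an island, since an exit of type $1$ has no
signal. So $e^+$ starts at $m+\rho$ and has size $n_*-m-\rho$. It is special and
ends at $n_*+\rho$.

Suppose $m=n_*$. If $i$ is a post, then $e$ is double. If $i$ is a port, then $e$
is near $o$, and $[o,o+2\theta]$ contains exactly one marker, within $3W$ of
$o+\theta+K_2(\sigma,a)$. So $o$ is not pending, and there is no signal at $o$ by
Lemma~\ref{lem:disjoint}.

For type $\infty$, either $m$ is the first marker after $i$, or $m<i$ and $i$ is
pending. In the latter case $e^+$ has size at least $t_0-\rho$.
\end{proof}

\subsection{Offers and corrections}

We now say where cuts are allowed. Consider an episode $e$ of a word $w$, and
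measure positions from the start of $e$.

The \emph{value} of a port $b$ of direction $k$ is $x_k\varphi(w[0,b))$. For each
$r\in\Z_W$, we define a position $\beta_r\equiv r\pmod W$ with a value. If the
previous episode has a pending post whose (negative) position is congruent to
$r$, then $\beta_r$ is that post. Otherwise $\beta_r\in[0,W)$, and its value is
$0$ if it is not a port. Let $d_r$ be the position in $[2R,2R+Q)$ congruent to
$\beta_r$ modulo $Q$, and put
\[
\xi_r=(\text{value of }\beta_r)\,\varphi(w[\beta_r,d_r)).
\]
This is only used when a post is reached. The \emph{offers} of $e$ are:
\begin{itemize}
\item the ports that are among the $\beta_r$, that is, all ports but at most one;
\item for each slot $(r,s)$, the post of that slot with residue $\beta_r+Qs$
modulo $QP$ and value $\xi_r+\lambda(s)$, if it is reached.
\end{itemize}
Put $h(e)=(\varphi(w[W_{k-1},W_k)))_{k\in[N]}$. A port of direction $k$ is
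\emph{approved} if its line agrees with $h(e)$ in the first $k-1$ coordinates.
Posts are always approved. Whether a position is an approved offer, and with
which value, depends only on the prefix ending there.

A \emph{contact} is an offer followed by an exit, whether or not they are
approved. It is \emph{matched} if the offer is a port and equals the port of the
exit.

\begin{lemma}\label{lem:contacts}
The following hold in every word.
\begin{enumerate}
\item If several contacts end with the same episode, and that episode is not
long, then they are all matched and their offers lie in one episode.
\item No contact ends strictly between the offer and the end of a matched
contact. No contact ends with an episode that has a pending post.
\item Let a contact end at position $j$. If it has type $1$, assume that the
episode starting at $j$ is not special. Then no contact with its offer before $j$
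ends after $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first consider the contacts at the ports of one episode. They cannot include
both types $0$ and $1$, because a signal seen from one port is within $3W$ of
$\theta+K_0$ when seen from any other.

Those of type $0$ all use the same marker. So do those of type $1$, as the first
marker beyond $2\theta+W$ determines $o$. The position of this marker determines
$\kappa$, and in type $1$ also $a$, by Lemma~\ref{lem:disjoint}. As ports are
multiples of $10p$, it then determines the difference between the offer and the
port of the exit. Hence there is at most one such contact, or they are all
matched.

For point 1, we go through Lemma~\ref{lem:cases}. The above deals with short
episodes, with non-islands near a post, and with special episodes that follow a
short one. For an island, and for a special episode that follows one near a post,
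only that post can be the offer.

There remain double episodes. Suppose two contacts have distinct offers $o$ and
$o'$. By the spacing of the posts, the exit at $o$ has post $o'$ and the exit at
$o'$ has post $o$. Both use the only marker in $[o+o',o+o'+2\theta]$, hence the
same $\kappa$. But distinct posts offered in one episode have distinct slots,
which contradicts Lemma~\ref{lem:disjoint}.

For point 2, a matched contact that spans two episodes has type $1$ and starts in
a short episode. Only contacts of type $0$ at its ports could end with that
episode, and we excluded them. The second statement is read off
Lemma~\ref{lem:cases}, as an island has no pending post.

For point 3, a contact crossing $j$ has its offer in the episode $e$ ending at
$j$. By point 2 it does not have type $\infty$. So it has type $1$ and the next
episode is special. This settles the case where the given contact has type $1$.
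Also, $e$ is not long, which settles type $\infty$. If the given contact has type
$0$, then the two offers are either ports of a short episode or the same post.
Both are impossible.
\end{proof}

We can now define the tracks. Track $x\in V$ starts in state $x$. Its state is
multiplied by the image of each letter, and a \emph{correction} is added at the
end of each episode $e$. The state at the end of an episode always includes this
correction.
\begin{itemize}
\item If $e$ is long, of size $m$, put $r=m\bmod W$,
$n=\lfloor(m-\beta_r)/Q\rfloor\bmod P$ and $\Phi=\varphi(e[d_r,|e|))$. The
correction is $-(\xi_r+\chi(n))\Phi$.
\item If matched contacts with offers in an episode $e'$ end with $e$, the
correction is $c(h(e'))\varphi(u)$. Here $u$ runs from position $W$ of $e'$ to
the end of $e$.
\item If $e$ is not long and a single unmatched contact ends with it, the
correction is chosen so that a state equal to the value at the offer becomes the
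output of the exit at the end of $e$.
\item Otherwise the correction is $0$.
\end{itemize}
The corrections do not depend on $x$. So the final state on $w$ is an affine
function of $x$ with linear part $\varphi(w)$.

The correction of $e$ depends only on $e$ and the two preceding episodes. Indeed,
offers depend on their own episode and the previous one. The third case may also
involve the correction of the episode before $e$. That episode is then short or
near a post, so all contacts ending with it have their offers in it.

\begin{lemma}\label{lem:sound}
Consider a contact whose offer and exit are approved. A track whose state at the
offer is the value of the offer has the output of the exit as its state at the
end of the contact.
\end{lemma}

\begin{proof}
For an unmatched contact of type $0$ or $1$, this holds by definition. For a
matched one, approval means that $h=h(e')$ lies on the flat line of the port. By
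Lemma~\ref{lem:contacts}(2), the state at the end is
$(x_kh_1\cdots h_N+c(h))\varphi(u)$, which is the output.

Consider a contact of type $\infty$ ending with the long episode $e$, and let $i$
be the position of its offer. Then $i\equiv m\equiv r\pmod W$. So $i$ is either
the offered post of a slot $(r,s)$, or $\beta_r$, in which case we put $s=0$. In
both cases $n-s\in T$.

The positions $i$ and $d_r$ are congruent modulo $Q$. They lie in a common
periodic factor that extends at least $Q$ letters beyond both. Hence
$\varphi(w[i,|e|))=\Phi$. No non-zero correction is added between $i$ and the end
of $e$, by Lemma~\ref{lem:contacts}(2). So the state just before the correction
of $e$ is $(\xi_r+\lambda(s))\Phi$. After it, the state is
$(\lambda(s)-\chi(n))\Phi=-\chi(n-s)\Phi$, which is the output.
\end{proof}

\begin{definition}
An episode followed by two further episodes is \emph{exceptional} in either of
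the following cases:
\begin{itemize}
\item its size is at least $2t_0$;
\item every port $b$ is followed by an exit with port $b$ which, if it has type
$1$, is not followed by a special episode.
\end{itemize}
\end{definition}

By Lemma~\ref{lem:cases}, this depends only on the three episodes.

\begin{lemma}\label{lem:complete}
For every track and every exceptional episode $e$, there is a contact with its
offer in $e$ that satisfies the hypotheses of Lemma~\ref{lem:sound} for this
track. If it has type $1$, it is followed by a non-special episode.
\end{lemma}

\begin{proof}
Suppose $m\geq2t_0$. The offered posts of the slots $(r,s)$, for $s\in S$, are
congruent modulo $Q$. Each is preceded by at least $Q$ letters of the periodic
factor $w[\theta+R,m)$. So the track has the same state $y$ at all of them.
Choose $s$ with $\lambda(s)=y-\xi_r$ and $n-s\in T$. The corresponding post has
value $y$ and is followed by an exit of type $\infty$.

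Otherwise, choose a flat line through $h(e)$ in a direction $k$ such that $x_k$
is the state at the start of $e$. At least one of its two ports is an offer, and
it gives the required contact.
\end{proof}

\section{Ordinary sequences of episodes}\label{sec:channel}

In this section, we show that Proposition~\ref{ptn:inner} applies between
exceptional episodes.

Let $E$ be the finite set of episodes of size less than $2t_0$. A triple is
forbidden if its first episode is exceptional. A dense station $z$ provides the
offsets $z+s$ for all $s\in S'$. Any other station $z$ provides the single offset
$z+s$, for the element $s\in S'$ attached to it. We put $g(z+s)=\lambda'(s)$ and
$\nu(e)=\chi'(|e|\bmod p)$. Let $C_0$ be three times an upper bound for
$2t_0+4\rho$, so that $C_0$ exceeds the length of any three words of $E$.

\begin{proposition}\label{ptn:channel}
These data form a channel over $\G$.
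\end{proposition}

\begin{proof}
Let $w=ev$ be as in Definition~\ref{def:channel}, and let $m$ be the size of $e$.
Given a message, choose $s\in S'$ such that $\lambda'(s)$ is this message and
$|e|-s\in T'$ modulo $p$. We shall use an offset $q=z+s$.

A \emph{variant} is a word $u\cdot w[q,|w|)$ such that $|u|$ is an offset
$q'=z'+s'$. Put $\delta=q'-q$. Then $|\delta|<X$, and $\delta$ is within $p$ of
$z'-z$. From position $X$ on, the markers of the variant are those of $w$ shifted
by $\delta$. It suffices to show that the first episode $e'$ of each variant is
exceptional or has length $|e|+\delta$. Indeed, the first alternative is excluded
for the variants considered in Definition~\ref{def:channel}, by the choice of
$C_0$. In the second, as stations are multiples of $p$,
\[
\nu(e')-g(q')=\chi'(|e|-s)=\nu(e)-g(q).
\]
Variants with $q'=q$ always have the right length. We distinguish three cases.

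\step{Case 1: there are a post $o$ with $m>o-R-X$, a port $a$, an element
$\kappa\in K_1$ and a marker $n$ with $|n-(o+\theta+\kappa-a)|\leq3p$.}

Say that an exact station $z$ is \emph{spoiled} if cutting at its offset gives a
variant with $z'\neq z$ that has a marker within $4W$ of $\theta+K_0$. Such a
marker comes from the only marker $n_0$ of $w$ in $[0,2\theta]$. Then
$n_0-\theta$ is within $5W$ of $\kappa_0+z-z'$ for some $\kappa_0\in K_0$. This
signed sum is determined by $n_0$, and $z$ is one of its at most two stations
with positive coefficient. So at most two stations are spoiled.

Let $\sigma$ be the slot of $o$. At least three exact stations attached to $s$,
$\sigma$ and $a$ fit $\kappa$. Let $z$ be one that is not spoiled. A variant with
$z'\neq z$ has the marker $n+\delta$ within $4p$ of
$o+\theta+(\kappa-z+z')-a$, and $\kappa-z+z'\in K_2(\sigma,a)$. It has no marker
in $[\theta+X,m-X)$ and none within $4W$ of $\theta+K_0$. Therefore each of its
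ports $b$ is followed by an exit of type $1$ with port $b$, ending at
$m+\delta+\rho$. So $e'$ is exceptional, unless $w[m+\rho,|w|)$ starts with a
special episode. In that event, we say that $e$ is \emph{bad of the first kind}.

\smallskip
In the remaining cases, we assume that Case 1 does not hold and we use a station
$z$ that is not exact. Then \emph{a first episode of size $m+\delta$ is not an
island}, so it has length $m+\delta+\rho$. Indeed, a signal at a reached post $o$
would give $m>o-R-X$ and a marker of $w$ within $3p$ of
$o+\theta+(\kappa_0+z-z')-a$, with $\kappa_0\in K_0$. This is Case 1. In
particular $|e|=m+\rho$, and a first episode of size $m+\delta$ has the right
length.

\step{Case 2: there is no marker in $(\theta-p,\theta+p)$.}

If $m\leq\theta+2X$, use the smallest station, so that $\delta>-p$. The marker
$m+\delta$ stays above $\theta$, and no other marker is close. Otherwise use the
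largest station, so that $\delta<p$. The markers below $\theta$ stay below
$\theta$, and $m+\delta>\theta$. Either way every variant has size $m+\delta$.

\step{Case 3: there is a marker $n_0\in(\theta-p,\theta+p)$.}

Use the sparse station $z$ attached to $s$. In a variant with $z'\neq z$, the
marker $n_0+\delta$ is a signal when seen from each port $b$, with port $b$ and
$\kappa=z'-z$. So $e'$ is exceptional unless this signal is void, which means
that $z'<z$ and that $w$ has no marker in $(n_0,n_0+2\rho]$. If it is void and
$n_0<\theta$, the variant has size $m+\delta$. The only remaining possibility is
that $m=n_0<\theta+p$ and $w$ has no marker in $(m,m+2\rho]$. We then say that
$e$ is \emph{bad of the second kind}.

\smallskip
Every episode that is not bad is thus usable. Suppose $e$ is bad of the first
kind. The first marker from $m+\rho+\theta$ on is then within $5R$ of $m+o'$, for
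some post $o'$. Whether or not $e$ is an island,
$m+\rho\leq|e|\leq m+3\rho+3R$. So the next episode has size between
$o'-3\rho-8R$ and $o'-\rho+5R$. It is neither short nor near a post, so it is not
bad.

Suppose $e$ is bad of the second kind. The next episode then has size greater
than $\rho$, so it is not bad of the second kind. Hence three consecutive
episodes cannot all be bad.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

In this last section, we assemble the expression. It is enough to prove that, for
all $x,y\in V$, the set $L_{x,y}$ of words on which track $x$ ends in state $y$
has height at most two. Each $\varphi^{-1}(m)$ is a Boolean combination of these
sets.

\paragraph{Classes of episodes.}
Each episode of $E$ forms a class by itself. The other episodes are classified by
their prefix of length $t_0$, their suffix of length $\rho$ and their length
modulo $QP$. There are finitely many classes. Each is a regular subset of some
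$uv^*u'$, by periodicity, and so has height at most one.

Each episode in a word acts on states by an element of $M'$, its \emph{map}. This
map depends only on the classes of the episode and of its two predecessors.
Indeed, for an episode outside $E$, its class and its predecessor determine its
image under $\varphi$ as well as $r$, $n$, $\xi_r$ and $\Phi$. Also, a long
episode has no influence on later corrections.

Exits and remainders are periodic apart from a bounded prefix and a bounded
suffix. So the approved exits with given type and output form a language of
height at most one. So do the remainders with a given image under $\varphi$.

\paragraph{Plain products.}
A product of episodes $e_1\cdots e_n$ is \emph{plain} if $n\leq4$ or if
$e_2\cdots e_{n-2}$ is ordinary. Its \emph{profile} consists of the composition
of its maps and the classes of its last two episodes, as far as these exist.

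The plain products with a given profile form a language of height at most one.
For $n\leq4$, they form a finite union of products of classes. For $n\geq5$, fix
the classes of $e_1,e_2,e_3$ and of $e_{n-3},\dots,e_n$. This fixes the first
three maps and the last two. The composition of the others is a condition of
height at most one on $e_2\cdots e_{n-2}$, by Propositions~\ref{ptn:inner}
and~\ref{ptn:channel}. The first two and last two episodes of this factor are
prescribed by intersecting with languages $ee'E^*$ and $E^*ee'$.

Consequently, the following two languages have height at most one, being finite
unions of products of the languages just considered.
\begin{itemize}
\item $A_x$ consists of the words made of a plain product and of the beginning of
an episode up to an approved offer, such that the state of track $x$ there is the
value of the offer.
\item $B_{x,y}$ consists of the words of $L_{x,y}$ made of a plain product and a
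remainder.
\end{itemize}

\paragraph{The expression.}
Let $U_z$ be the set of approved exits of type $0$ or $\infty$ with output $z$,
and let $U'_z$ be the corresponding set for type $1$. Let $\mathcal N$ be the set
of non-special episodes. For a language $Y$, put
\[
z\triangleright Y=U_zY\cup U'_z(Y\cap\mathcal N\Sigma^*).
\]
This has height at most one if $Y$ has. The theorem follows from the equality
\[
L_{x,y}=B_{x,y}\;\cup\;A_x\Bigl(\bigcup_{z\in V}z\triangleright A_z\Bigr)^{*}
\Bigl(\bigcup_{z\in V}z\triangleright B_{z,y}\Bigr).
\]

To prove it, call a position a \emph{break} if it is the end of a contact that
has type $0$ or $\infty$, or that has type $1$ and is followed by a non-special
episode. By Lemmata~\ref{lem:cases} and~\ref{lem:contacts}, a break is the end of
an episode without a pending post, and no contact crosses it. So the episodes,
offers, contacts and corrections after a break are those of the suffix regarded
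as a word by itself.

\step{Inclusion from right to left.}
The inclusion of $B_{x,y}$ is clear. Suppose a prefix ends at an approved offer
whose value is the state of track $x$, as the words of $A_x$ do. Continue it by a
word of $z\triangleright Y$. The exit completes a contact, which ends at a break.
By Lemma~\ref{lem:sound}, track $x$ has state $z$ there. From then on it behaves
like track $z$ of the suffix. If $Y=A_z$, we are back in the initial situation.
If $Y=B_{z,y}$, the final state is $y$. We conclude by induction on the number of
factors.

\step{Inclusion from left to right.}
Let $w\in L_{x,y}$ have episodes $e_1,\dots,e_n$. If none of
$e_2,\dots,e_{n-2}$ is exceptional, the product $e_1\cdots e_n$ is plain and
$w\in B_{x,y}$. Otherwise let $e_j$ be the first exceptional one among them, so
that $e_1\cdots e_{j-1}$ is plain. Lemma~\ref{lem:complete} gives a factorisation
$w=uvw'$, where $u\in A_x$ and $v$ is an approved exit ending at a break. If $v$
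has type $1$, then $w'$ starts with a non-special episode. By
Lemma~\ref{lem:sound}, $w'\in L_{z,y}$, where $z$ is the output of $v$.

We repeat the argument with $w'$. The word of $A_z$ or $B_{z,y}$ that it produces
contains the whole first episode of $w'$. So the condition involving $\mathcal N$
is met whenever $v$ has type $1$. This gives the required factorisation and
completes the proof of Theorem~\ref{thm:main}.\qed

\section{Conclusion}

Every regular language has generalised star-height $0$, $1$ or $2$. In the
expressions we constructed, the inner stars are moreover applied only to finite
languages. Height $0$ is characterised by Sch\"utzenberger's theorem, so what is
left of the generalised star-height problem is the distinction between the two
other values.

Proposition~\ref{ptn:inner} shows that one level of stars can evaluate any finite
monoid, even through arbitrary additive noise, as long as both sides of a cut
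agree on the parsing of what follows. We needed the second level to count inside
long periodic factors and to remove the configurations in which this agreement
fails. We do not know whether these two tasks can be absorbed by the first level,
or whether they can be turned into a language of height two.

\begin{thebibliography}{99}
\bibitem{BR} T.~Bourne and N.~Ru\v{s}kuc. On the star-height of subword counting
languages and their relationship to Rees zero-matrix semigroups.
\emph{Theoretical Computer Science}, 653, 2016.
\bibitem{Brz} J.~A. Brzozowski. Open problems about regular languages. In
\emph{Formal Language Theory: Perspectives and Open Problems}. Academic Press,
1980.
\bibitem{DS} F.~Dejean and M.-P. Sch\"utzenberger. On a question of Eggan.
\emph{Information and Control}, 9, 1966.
\bibitem{Egg} L.~C. Eggan. Transition graphs and the star-height of regular
events. \emph{Michigan Mathematical Journal}, 10, 1963.
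\bibitem{EL} P.~Erd\H{o}s and L.~Lov\'asz. Problems and results on 3-chromatic
hypergraphs and some related questions. In \emph{Infinite and Finite Sets}.
North-Holland, 1975.
\bibitem{FW} N.~J. Fine and H.~S. Wilf. Uniqueness theorems for periodic
functions. \emph{Proceedings of the American Mathematical Society}, 16, 1965.
\bibitem{Gro} N.~Grosshans. A note on the join of varieties of monoids with
$\mathbf{LI}$. In \emph{MFCS 2021}, LIPIcs 202, article 51, 2021.
\bibitem{Hen} W.~H. Henneman. \emph{Algebraic Theory of Automata}. PhD thesis,
MIT, 1971.
\bibitem{Kri} W.~Krieger. On the subsystems of topological Markov chains.
\emph{Ergodic Theory and Dynamical Systems}, 2, 1982.
\bibitem{OAI} OpenAI. Generalized star height at most three. Preprint,
25 September 2026, \texttt{github.com/openai/math}.
\bibitem{PS} J.-\'E. Pin and H.~Straubing. Some results on
$\mathcal C$-varieties. \emph{RAIRO Theoretical Informatics and Applications},
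39, 2005.
\bibitem{PST} J.-\'E. Pin, H.~Straubing and D.~Th\'erien. Some results on the
generalized star-height problem. \emph{Information and Computation}, 101, 1992.
\bibitem{Sch} M.-P. Sch\"utzenberger. On finite monoids having only trivial
subgroups. \emph{Information and Control}, 8, 1965.
\bibitem{Str} H.~Straubing. On logical descriptions of regular languages. In
\emph{LATIN 2002}, LNCS 2286, 2002.
\end{thebibliography}

\appendix
\section{Missing proofs}

We use the local lemma~\cite{EL} in the following form. Suppose each of finitely
many events has probability at most $\pi$ and is mutually independent of all but
at most $d\geq1$ of the others. If $4\pi d\leq1$, then with positive probability
none of them occurs.

\begin{proof}[Proof of Lemma~\ref{lem:lines}]
Let $N=n|J|$ and let each $j\in J$ occur $n$ times among the $j_k$. Choose the
values of $c$ outside the prescribed line uniformly and independently. For
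$h\in H^N$ and $j\in J$, consider the event that no direction $k$ with $j_k=j$
works at $h$.

At most one line through $h$ contains a prescribed point other than $h$. Given
$c(h)$, the other directions work independently, each with probability
$|G|^{1-|H|}$. So the event has probability at most $(1-|G|^{1-|H|})^{n-1}$.

The event depends only on the values of $c$ within Hamming distance one of $h$.
So it is mutually independent of the events at distance greater than two, that
is, of all but $O(n^2)$ events. The local lemma applies as soon as $n$ is large
enough in terms of $H$, $J$ and $G$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:select}]
By composing with a surjection, we may assume that $\mathcal T$ is a space. Apply
Lemma~\ref{lem:lines} with $G=\mathcal T$, with $J=\mathcal T^H$ and with
$f_{h,k}(a)=-j_k(a-h_k)$. We obtain $K$ and $c\colon H^K\to\mathcal T$. Put
$G_1=H^K\times\mathcal T^H$ and
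\[
C(h,\psi)=c(h)+\psi(h_1+\dots+h_K),
\]
and let $\iota_\kappa$ be the inclusion of the $\kappa$-th factor $H$.

For point 1, let $\tau=(h,\psi)$ and put
$j(a)=\gamma(a)-\psi(h_1+\dots+h_K+a)$. The lemma gives a $\kappa$ for which
$C(\tau+\iota_\kappa(a))-\gamma(a)$ does not depend on $a$. This difference
vanishes at $a=0$.

For point 2, take $h=0$ and $\psi(a)=\gamma(a)-c(h[\kappa\leftarrow a])$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:clock}]
Apply Lemma~\ref{lem:lines} with $H=\{0,1,2\}$ and $J=G$, and write $v_k$ for
$j_k$. Let $p_1,\dots,p_N\geq9$ be pairwise coprime, let $P$ be their product and
identify $\Z_P$ with $\prod_k\{0,\dots,p_k-1\}$. Split each factor into three
consecutive intervals, numbered $0,1,2$, of at least three elements each. Every
$n\in\Z_P$ then lies in a \emph{cell} $h(n)\in H^N$.

Put $f_{h,k}(a)=-p_kv_k$ if $(h_k,a)=(2,0)$, put $f_{h,k}(a)=p_kv_k$ if
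$(h_k,a)=(0,2)$, and put $f_{h,k}(a)=0$ otherwise. Let $c$ be given by the lemma,
and define
\[
S=\{0,1,2\}^N,\qquad\lambda(s)=\sum_ks_kv_k,\qquad
\chi(n)=\sum_kn_kv_k+c(h(n)).
\]
Let $T$ be the set of all $t$ such that $\chi(t+s)=\chi(t)+\lambda(s)$ for all
$s\in S$. Only point 2 needs a proof.

Given $n$ and $x$, choose $s^0\in S$ such that the box $n-s^0+S$ lies in the cell
$h=h(n)$. Take a direction $k$ that works at $h$ and has $v_k=x-\lambda(s^0)$.
Obtain $s$ from $s^0$ by adding $1$ modulo $3$ to its $k$-th entry. Then
$\lambda(s)=x$.

The box $n-s+S$ lies in the cell $h$ and at most one neighbouring cell in
direction $k$. If the box does not pass from $p_k-1$ to $0$, then $c$ has the same
value on these cells. If it does, then $c$ increases by $p_kv_k$ there, which
compensates for the jump of $n_kv_k$. So, within the box, a unit step in any
direction $i$ adds $v_i$ to $\chi$. Hence $n-s\in T$.
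\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:markers}]
Let $u_1,\dots,u_q$ be the words of length $2\ell$ that are not $\ell$-periodic.
In a bi-infinite word, we select positions in $q$ stages. At stage $k$, we select
every position at which $u_k$ starts and which is at distance at least $\ell$
from all positions selected at earlier stages. Two occurrences of $u_k$ are at
least $\ell$ apart, so any two selected positions are.

Whether $n$ is selected depends only on $w[n-r,n+r)$, where $r=(q+4)\ell$. Put
$R=2r$, and let the marker words be the words of length $R$ whose centre is
selected. Each contains some $u_k$, so none is $\ell$-periodic. Point 1 is clear.

For point 2, extend $w$ to a bi-infinite word. No position in $[i+r,j+r)$ is
selected. Every occurrence of a $u_k$ starts at distance less than $\ell$ from a
selected position. So $w[n,n+2\ell)$ is $\ell$-periodic for
$i+r+\ell\leq n\leq j+r-\ell$. Two consecutive such factors overlap in $2\ell-1$
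letters, so they have the same least period by the theorem of Fine and Wilf.
Their union is therefore $\ell$-periodic, and it contains $w[i+R,j)$.
\end{proof}

\end{document}
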